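\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bC{\mathbb C}
\newcommand\bR{\mathbb R}
\newcommand\bQ{\mathbb Q}
\newcommand\bZ{\mathbb Z}
\newcommand\bF{\mathbb F}
\newcommand\CA{\mathcal A}
\newcommand\CC{\mathcal C}
\newcommand\CD{\mathcal D}
\newcommand\CH{\mathcal H}
\newcommand\CI{\mathcal I}
\newcommand\CN{\mathcal N}
\newcommand\CO{\mathcal O}
\newcommand\FT{\mathcal{FT}}
\newcommand\el{\mathsf{ell}}
\newcommand\res{\mathsf{res}}
\newcommand\EP{\mathsf{EP}}
\newcommand\Sh{\mathsf{Sh}}
\newcommand\ev{\mathsf{ev}}
\newcommand\wti{\widetilde}
\DeclareMathOperator{\Ext}{Ext}
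\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Log}{Log}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Almost characters of $p$-adic groups]{Almost characters and the elliptic nonabelian Fourier transform for $p$-adic groups in arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split simply connected semisimple $p$-adic group and $G_m$ its group of points over the unramified extension of degree $m$. Shintani descent takes the Frobenius-twisted characters of $G_m$ isometrically to elliptic characters of $G$. We prove that, in each depth, the descents of the irreducible tempered representations are independent of $m$, up to scalars, once $m$ is sufficiently divisible. This defines almost characters of $G$ and a nonabelian Fourier transform for all elliptic representations, for every $p$. On Iwahori-spherical representations the construction recovers the transform of Ciubotaru and Opdam.
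\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper constructs almost characters, and with them a nonabelian Fourier transform, for the elliptic representations of a $p$-adic group, with no restriction on the depth or on $p$. We first outline the construction. The precise definitions are in Sections \ref{s:gen} and \ref{s:ell}.

Let $F$ be a finite extension of $\bQ_p$ and $G$ the group of $F$-points of a split simply connected semisimple group. Let $\overline R(G)_\el$ be the space of complex virtual characters of $G$ modulo the properly induced ones. It carries the Euler--Poincar\'e inner product $\EP$. Following work of M\oe glin and Waldspurger \cite{MW}, Ciubotaru and Opdam \cite{CO} defined a transform $\FT^\vee_{u,\el}$ on the unipotent part of this space. One restricts to the maximal parahoric subgroups and applies Lusztig's Fourier transform \cite{Lu} on their reductive quotients. The transforms of the irreducible tempered characters are expected to be the unipotent almost characters proposed by Lusztig \cite{Lu2}. See \cite{Ci,ACR,ACR2} for later developments.

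That definition rests on Lusztig's classification for finite reductive groups, so it is not available in positive depth. For a group over $\bF_q$, however, almost characters can be defined without any classification. One takes the Frobenius-stable irreducible characters over $\bF_{q^m}$ and applies Shintani descent to their twisted traces. Kawanaka \cite{Kaw} conjectured that the result is independent of $m$, up to scalars, for sufficiently divisible $m$. See \cite{Sh} for reductive groups and \cite{De} for unipotent groups. We prove the analogous statement for $G$.

Let $F_m/F$ be unramified of degree $m$, with Frobenius $\sigma$, and let $G_m$ be the group of $F_m$-points. The norm correspondence used by Kottwitz \cite{Ko} gives an isometry $\Sh_m$ from the space of twisted elliptic characters of $G_m$ onto $\overline R(G)_\el$. In depth at most $r$ it fits into a commutative diagram
\begin{equation}\label{e:diagram}
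\xymatrixcolsep{5pc}\xymatrix{
\overline R(G_m\sigma)^r_\el \ar[r]^{\Sh_m}\ar[d]_{\res} & \overline R(G)^r_\el\ar[d]^{\res}\\
\overline\CC(G_m\sigma)^r\ar[r]_{\bigoplus_c\Sh_m} & \overline\CC(G)^r .}
\end{equation}
The vertical maps are given by restriction to parahoric subgroups, and the bottom map is Shintani descent on their finite Moy--Prasad quotients (Theorem \ref{t:isometry}).

For a $\sigma$-stable irreducible representation $V$ of $G_m$, let $\wti V$ be an extension to $G_m\rtimes\operatorname{Gal}(F_m/F)$. Let $\CA_m^r$ be the set of lines in $\overline R(G)_\el$ spanned by the nonzero vectors $\Sh_m(\wti V)$, where $V$ is tempered of depth at most $r$.

\begin{theorem}\label{t:main}
Let $r\ge0$ be an integer.
\begin{enumerate}
\item For $m$ sufficiently divisible, the set $\CA^r=\CA^r_m$ is independent of $m$. The same holds for its subsets coming from square integrable representations and from supercuspidal representations.
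\item The set $\CA^r$ is finite and spans $\overline R(G)^r_\el$. Each line coming from a square integrable representation is orthogonal to all the other lines.
\item Each line in $\CA^r$ is an eigenline of the twisting operator $\Sh_1$.
\end{enumerate}
\end{theorem}

We call the unit vectors on these lines the \emph{elliptic almost characters} of $G$. Their inner products with the irreducible tempered characters form the \emph{elliptic nonabelian Fourier transform}. For an Iwahori-spherical tempered $V$, the construction gives $\FT^\vee_{u,\el}(V)$ (Proposition \ref{p:unip}). For a regular depth-zero supercuspidal L-packet of $SL(2)$, it gives the stable and the endoscopic characters (Section \ref{s:SL2}). The theorem also yields canonical bijections between the $\sigma$-stable discrete series of different groups $G_m$ (Corollary \ref{c:bij}). We do not compute the transform in terms of Langlands parameters, and we do not address the conjectures of \cite{CO,ACR} on that question.

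The geometric approaches to almost characters in \cite{Lu2,BV,HHZ} concern unipotent or depth-zero objects. In positive depth, \cite{BC} constructs character sheaves on parahoric subgroups from generic data. We know of no earlier construction covering all elliptic representations.

The main work lies in part (1). Shintani descent for the individual parahoric subgroups does not tell us which compatible families of class functions come from irreducible tempered representations. We show that this property is detected by a single finite system of polynomial equations, whose coefficients count points on varieties over $\bF_{q^m}$. Irreducibility is encoded using the asymptotic Schur orthogonality relations of Kazhdan and Yom Din \cite{KY}. Temperedness is a system of inequalities on exponents. We carry it from one $m$ to another by showing that the exponents lie in a multiplicative group of rank one and applying Laurent's theorem \cite{La}. No classification of supercuspidal representations is used.

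\medskip
\noindent{\bf General notation.} A statement holds for $m$ \emph{sufficiently divisible} if it holds for all multiples of some positive integer. For a compact group $K$, $e_K$ is its Haar probability measure. We write $I_P$ for normalized parabolic induction, realized by right translation, and $V_U$ for the unnormalized Jacquet module.

\section{Generalities}\label{s:gen}

\subsection{Groups}
Let $\varpi$ be a uniformizer of $F$ and $\bF_q$ its residue field. Let $\breve G$ be the group of points over the completed maximal unramified extension, so that $G_m=\breve G^{\sigma^m}$. Fix a Chevalley model and a Borel subgroup $B=AU_0$. Let $\Delta$ be the set of simple roots and $W$ the Weyl group. Fix a $W$-invariant inner product $(~,~)$ on $X_*(A)\otimes\bR$. For $\alpha\in\Delta$, let $\omega_\alpha\in X_*(A)$ be a positive multiple of the fundamental coweight, and let $P_\alpha=M_\alpha U_\alpha$ be the corresponding maximal standard parabolic subgroup. Derived groups of Levi subgroups are again split and simply connected.

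When $m$ is understood, we denote a subgroup and its group of $F_m$-points by the same letter, and $\CO$ is the ring of integers of $F_m$. Let $K_0$ be the group of $\CO$-points and $K_n$ its $n$-th congruence subgroup. Their analogues in $\breve G$ are $\breve K_n$.

A constant is \emph{uniform} if it depends neither on $m$ nor on the representation under consideration. It may depend on $G$ and on the level. Subsets of the groups $G_m$ are \emph{uniformly bounded} if they lie in one bounded subset of $\breve G$.

The letter $c$ runs over the faces of the closed fundamental alcove. Since $G$ is simply connected, the stabilizer of $c$ is the parahoric subgroup $P_c$. For an integer $r\ge0$, the Moy--Prasad subgroup $P_{c,r+}$ depends only on $c$, and it contains $K_{r+2}$. The quotient $P_c/P_{c,r+}$ is the group of $\bF_{q^m}$-points of a connected algebraic group $\mathsf P_c$ over $\bF_q$. An irreducible representation has depth at most $r$ if it has a nonzero $P_{c,r+}$-fixed vector for some $c$.

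\subsection{Hecke operators and exponents}\label{s:hecke}
Fix $n\ge1$. Put $K=K_n$ and $K_M=K\cap M$, and let $\CH$ be the Hecke algebra of $(G_m,K)$. Write $[g]=e_Kge_K$ and $T_\lambda=[\varpi^\lambda]$. The distinct elements $k_1T_\lambda k_2$, with $k_i\in K_0$ and $\lambda$ dominant, form a basis of $\CH$. We have $T_\lambda T_\mu=T_{\lambda+\mu}$ for dominant $\lambda,\mu$. Put $T_\alpha=T_{\omega_\alpha}$.

Let $V$ be irreducible with $V^K\neq0$. Its \emph{$\alpha$-exponents} are the eigenvalues of $\varpi^{\omega_\alpha}$ on $V_{U_\alpha}$. They are also the nonzero eigenvalues of $T_\alpha$ on $V^K$. By the geometric lemma, the minimal polynomial of $\varpi^{\omega_\alpha}$ on $V_{U_\alpha}$ has degree at most $|W|$.

Define $h_\alpha>0$ by $\delta_{P_\alpha}(\varpi^{\omega_\alpha})^{1/2}=q^{-mh_\alpha}$; it is independent of $m$. Casselman's criterion \cite[III.1, III.2]{Wa} says that $V$ is tempered if and only if
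\begin{equation}\label{e:casselman}
|z|\le q^{-mh_\alpha}\quad\text{for all $\alpha\in\Delta$ and all $\alpha$-exponents $z$.}
\end{equation}
It is square integrable if and only if all these inequalities are strict. It is supercuspidal if and only if it has no exponents.

\subsection{The $\mu$-function}
Let $\rho$ be an irreducible supercuspidal representation of a Levi subgroup $L$. Harish-Chandra's $\mu$-function is a product of factors $\mu_\beta$ over the reduced roots $\beta$ of the center of $L$, taken up to sign \cite[V.2]{Wa}. By Silberger \cite{Si2}, each factor, viewed as a function of the unramified twist, is either a nonzero constant or a nonzero multiple of
\begin{equation}\label{e:mu}
\frac{(1-X^2)(1-X^{-2})}{(1-aX)(1-aX^{-1})(1+bX)(1+bX^{-1})},\qquad 0<a<1,\quad 0<b\le1.
\end{equation}
Here $X$ is a coordinate on the unramified twists in the direction of $\beta^\vee$, and the reflection in $\beta$ acts by $X\mapsto X^{-1}$.

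If $(L,\rho)$ is the cuspidal support of a discrete series representation of a Levi subgroup $M$, then the roots $\beta$ in $M$ with $\mu_\beta(\rho)=\infty$ span the same space as all the roots in $M$ \cite[Corollaire 8.7]{He}.

\subsection{Twisted characters}
Let $\wti V$ be a representation of finite length of $G_m\rtimes\operatorname{Gal}(F_m/F)$. Its twisted character is the distribution $f\mapsto\tr(f\sigma\mid\wti V)$ on $G_m$. Let $R(G_m\sigma)$ be the complex span of the twisted characters, and $R(G_m\sigma)^r$ the span of those of depth at most $r$. Let $\CD(G_m\sigma)$ be the space of locally integrable functions on $G_m$ that are invariant under twisted conjugation $g\mapsto x^{-1}g\sigma(x)$. The untwisted analogues for $G$ are $R(G)$, $R(G)^r$ and $\CD(G)$.

\begin{theorem}\label{t:density}
\begin{enumerate}
\item {\rm(Clozel \cite{Cl})} Every twisted character is given by a function in $\CD(G_m\sigma)$.
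\item {\rm(Waldspurger \cite[5.5]{MW2}; see also \cite{KR})} If $f\in C_c^\infty(G_m)$ is killed by all tempered twisted characters, then all its strongly regular twisted orbital integrals vanish.
\end{enumerate}
\end{theorem}

The untwisted statements are due to Harish-Chandra and to Kazhdan \cite{Ka}. By the Weyl integration formula, a function $f$ satisfying the conclusion of (2) is killed by every element of $\CD(G_m\sigma)$.

\section{Elliptic representations}\label{s:ell}

\subsection{The Euler--Poincar\'e pairing}
Fix $r$. For $\theta\in\CD(G_m\sigma)$, let $\theta_c$ be the function on $\mathsf P_c(\bF_{q^m})$ obtained by averaging $\theta$ over the cosets of $P_{c,r+}$. For the twisted character of $\wti V$, the value $\theta_c(g)$ is the trace of $g\sigma$ on $V^{P_{c,r+}}$.

Put $\res\,\theta=(\theta_c)_c$ and let $\CC(G_m\sigma)^r=\res\,\CD(G_m\sigma)$. This space is finite dimensional. Every linear form on it is given by a test function on $G_m$. Hence Theorem \ref{t:density} shows that it is spanned by the twisted characters of the $\sigma$-stable irreducible tempered representations of depth at most $r$. Define
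\begin{equation}\label{e:EP}
\EP(\theta,\theta')=\sum_c\frac{(-1)^{\dim c}}{|\mathsf P_c(\bF_{q^m})|}\sum_{g\in\mathsf P_c(\bF_{q^m})}\overline{\theta_c(g)}\,\theta'_c(g).
\end{equation}
The Schneider--Stuhler resolution \cite{SS,MS} is functorial, and $\sigma$ fixes the alcove pointwise. So for representations of depth at most $r$,
\begin{equation}\label{e:Ext}
\EP(\wti V,\wti V')=\sum_i(-1)^i\tr\big(\sigma\mid\Ext^i_{G_m}(V,V')\big).
\end{equation}
In particular, $\EP$ is well defined on $R(G_m\sigma)$, and irreducible representations with different cuspidal supports are orthogonal. We write $\overline R(G_m\sigma)_\el$, $\overline R(G_m\sigma)^r_\el$ and $\overline\CC(G_m\sigma)^r$ for the quotients by the radical of $\EP$.

The same definitions apply to $G$ without a twist. There $\EP$ is positive semidefinite. Its radical is the span of the properly induced characters, which is also the space of virtual characters vanishing on the regular elliptic set \cite{Ka,SS}. Thus $\overline R(G)_\el$ is the usual elliptic space. By construction, the vertical maps in \eqref{e:diagram} are isometric isomorphisms.

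\subsection{The norm map}
Call $g\in G_m$ \emph{$\sigma$-compact} if $g\sigma(g)\cdots\sigma^{m-1}(g)$ is a compact element. This is an open and closed condition. It means that $g\sigma$ has a fixed point in the building, or equivalently that a twisted conjugate of $g$ lies in some $P_c$. By Lang's theorem for parahoric subgroups, we may then write $g=x^{-1}\sigma(x)$ with $x\in\breve G$. Set
\[
\CN_m(g)=\sigma^m(x)x^{-1}\in G.
\]
The element $g$ determines $x$ up to left multiplication by $G$, and $\CN_m(g)$ determines $x$ up to right multiplication by $G_m$. Applying Lang's theorem to $\sigma^m$ as well, we see that $\CN_m$ is a bijection from the $\sigma$-compact twisted classes of $G_m$ onto the compact conjugacy classes of $G$.

The same formula defines Shintani's bijection from the twisted classes of $\mathsf P_c(\bF_{q^m})$ to the classes of $\mathsf P_c(\bF_q)$. Conjugation by $x$ identifies the two centralizers, so corresponding classes occupy the same proportion of their groups. Hence $\Sh_m\psi=\psi\circ\CN_m^{-1}$ is an isometry on class functions.

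\begin{theorem}\label{t:isometry}
There is a unique linear map $\Sh_m:\overline R(G_m\sigma)_\el\to\overline R(G)_\el$ such that $\Sh_m(\theta)=\theta\circ\CN_m^{-1}$ almost everywhere on the regular elliptic set. It is an isometric isomorphism, and \eqref{e:diagram} commutes for every $r$.
\end{theorem}

\begin{proof}
Passing to the limit over $r$, we see that $\CN_m$ is a measure preserving homeomorphism from the space of twisted classes of $P_c\subset G_m$ to the space of classes of $P_c\cap G$. For $\theta\in\CD(G_m\sigma)$, let $\theta'$ be the extension by zero of $\theta\circ\CN_m^{-1}$. Then $\theta'\in\CD(G)$ and $\theta'_c=\Sh_m\theta_c$. The construction can be reversed. So $\bigoplus_c\Sh_m$ is an isomorphism $\CC(G_m\sigma)^r\to\CC(G)^r$ preserving $\EP$. This defines an isometric top arrow in \eqref{e:diagram} for each $r$, and shows that the twisted pairing is positive semidefinite.

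Let $\theta\in R(G_m\sigma)^r$, with images $v_r$ and $v_{r'}$ for $r\le r'$. The Euler--Poincar\'e function $f_\pi$ of a representation $\pi$ of $G$ is, modulo commutators, independent of the level used to define it. For $\pi$ of depth at most $r'$, formula \eqref{e:EP} gives
\[
\EP(\pi,v_{r'})=\theta'(f_\pi),
\]
and likewise for $r$. So $v_r$ is the orthogonal projection of $v_{r'}$ to $\overline R(G)_\el^r$. The two vectors have the same norm, so they are equal; call this vector $v$.

Now $\theta'$ and $v$ agree on every $f_\pi$. These functions span the elliptic cocenter \cite[Theorems 3.3, 3.4]{Da}, which contains every function supported on the regular elliptic set. Therefore $\theta'=v$ almost everywhere on that set. This property determines $v$.
\end{proof}

\subsection{Finiteness}
Call a $\sigma$-stable irreducible $V$ \emph{$\sigma$-elliptic} if $\EP(\wti V,\wti V)\ne0$.

\begin{proposition}\label{p:finite}
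The set $\bigcup_{m\ge1}\CA^r_m$ is finite.
\end{proposition}

\begin{proof}
Let $e=\dim\overline R(G)^r_\el$. At most $|W|$ irreducible representations share a cuspidal support, and distinct supports are orthogonal. So $G_m$ has at most $e|W|$ irreducible $\sigma$-elliptic representations of depth at most $r$. The same bound holds for the irreducible elliptic representations of $G$ of depth at most $r$. By \eqref{e:EP}, both sets are stable under $\operatorname{Aut}(\bC)$.

Choose irreducible $\pi_1,\dots,\pi_e$ giving a basis of $\overline R(G)^r_\el$. Let $V$ be tempered and $\sigma$-elliptic of depth at most $r$, and put $x_i=\EP(\pi_i,\Sh_m\wti V)$. Evaluating \eqref{e:EP} on the groups $\mathsf P_c(\bF_q)$ shows that $x_i\prod_c|\mathsf P_c(\bF_q)|$ is a cyclotomic integer.

The product $x_i\overline x_j$ does not depend on the choice of $\wti V$. Its conjugate under $\tau\in\operatorname{Aut}(\bC)$ is the corresponding number for $V^\tau,\pi_i^\tau,\pi_j^\tau$. So its degree over $\bQ$ is uniformly bounded.

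By \cite{OS}, $\Ext^i(V,V)$ is a space of R-group invariants in $\kappa^*\otimes\kappa\otimes\bigwedge^i\mathfrak a$. Here $\kappa$ is an irreducible projective representation of the R-group and $\dim\mathfrak a\le|\Delta|$. Hence $\sum_i\dim\Ext^i(V,V)\le2^{|\Delta|}|W|$. By \eqref{e:Ext}, this bounds $\EP(\wti V^\tau,\wti V^\tau)$ for every $\tau$. The Cauchy--Schwarz inequality now bounds all conjugates of $x_i\overline x_j$ uniformly.

Only finitely many algebraic numbers have bounded degree, denominator and conjugates. Since the matrix $(x_i\overline x_j)$ determines the line through $\Sh_m\wti V$, the proposition follows.
\end{proof}

\section{Jacquet modules}

\subsection{Stabilization}
We need a uniform version of Bernstein's stabilization theorem. Effective bounds of this kind, linear in the level, are the subject of \cite{GLMS,AGKS}, and we claim no novelty for the next proposition. We include a proof because we need the bound to be independent of $m$.

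Fix a regular dominant coweight $\eta$. For the unipotent radical $U$ of a standard parabolic subgroup, put $U[k]=\varpi^{-k\eta}U(\CO)\varpi^{k\eta}$.

\begin{proposition}\label{p:stab}
For each $n$ there is a uniform $k$ with the following property. Let $V=I_Q(\rho)$ with $\rho$ irreducible supercuspidal, where $Q=G_m$ is allowed, and let $P=MU$ be standard. If $v\in V^{K_n}$ has image zero in $V_U$, then $e_{U[k]}v=0$.
\end{proposition}

We use it in the following form. Let $\omega$ be a coweight that is central in $M$ and strictly positive on the roots of $U$. For $v\in V^K$ we have $T_\omega^Nv=\varpi^{N\omega}e_{U'}v$, where $U'=\varpi^{-N\omega}(U\cap K)\varpi^{N\omega}$. So there is a uniform $N$ such that, for every polynomial $p$,
\begin{equation}\label{e:stab}
p(\varpi^\omega)V_U=0\quad\Longrightarrow\quad T_\omega^N\,p(T_\omega)V^K=0.
\end{equation}
The proposition and \eqref{e:stab} pass to subrepresentations, hence to all irreducible representations. Conjugating by $K_0$ gives them for opposite parabolic subgroups too.

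\begin{proof}
We use induction on the rank of $G$.

\smallskip
\emph{Step 1: $Q$ is proper.} We may assume that $Q$ is standard, with Levi factor $L$. Order the double cosets $QwB$ by the lengths of their shortest representatives $w$. Suppose that $v$ vanishes on the cosets preceding $QwB$. We show that $e_{U[k]}v$ also vanishes on $QwB$, for a uniform $k$. This suffices, because $e_{U[k]}v$ has uniformly bounded level and image zero in $V_U$, so the argument can be repeated at most $|W|$ times.

We first bound the support of $v$ on $QwB$. Let $w=s_1\cdots s_l$ be reduced. A point of $B\backslash BwB$ is represented by a product $k_1\cdots k_l$, where $k_i\notin B$ lies in the copy of $SL(2,\CO)$ attached to $s_i$. If some $k_i$ lies in $B(\CO)K$, then the product lies in $Bw'BK$ with $w'$ shorter than $w$, and $v$ vanishes there. Otherwise $k_i=b_is_ib_i'$ with $b_i,b'_i\in B$ uniformly bounded. Multiplying out along the reduced word, we find that $v|_{QwB}$ is supported in $QwU_0[k_0]$ for a uniform $k_0$.

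Let $k\ge k_0$. It is enough to evaluate $e_{U[k]}v$ on $wU_0[k_0]$. The group $U_0[k_0]$ normalizes $U[k]$. After replacing $v$ by a translate under this group, we only need the value at $w$.

Factoring $U_0$ into root subgroups shows that $u\mapsto v(wu)$, for $u\in U$, is supported in $(U\cap w^{-1}Qw)U[k_0]$. Therefore $(e_{U[k]}v)(w)$ is a positive multiple of $\rho(e_{Y_k})y$, where
\[
y=(e_{U[k_0]}v)(w),\qquad Y_k=L\cap wU[k]w^{-1}.
\]
The group $L\cap wUw^{-1}$ is the unipotent radical of a parabolic subgroup of $L$. If it is trivial, then $y=0$, because $e_{U[k]}v=0$ for large $k$. If it is nontrivial, note that $y$ has uniformly bounded level and that the restriction of $\rho$ to $L_{\rm der}$ is a sum of supercuspidal representations. The induction hypothesis for $L_{\rm der}$ then gives $\rho(e_{Y_k})y=0$ for a uniform $k$.

\smallskip
\emph{Step 2: $V$ is supercuspidal.} It suffices to bound uniformly the support of a nonzero $K$-biinvariant matrix coefficient $f$. Indeed, $\|e_{U[k]}v\|^2$ is then, for a uniform $k$, a multiple of $\int_U\<uv,v\>\,du=0$.

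Let $S$ be the set of dominant $\mu$ such that $f$ is nonzero on $K_0\varpi^\mu K_0$. Let $\lambda\in S$ have maximal norm. For a proper standard Levi subgroup $M$, write $\lambda=\xi+\lambda^M$, with $\xi$ central in $M$ and $\lambda^M$ in the span of the coroots of $M$. Put $a=\min_{\alpha\in\Delta\setminus\Delta_M}\<\alpha,\lambda\>$, so that $\<\alpha,\xi\>\ge a$ for $\alpha\in\Delta\setminus\Delta_M$.

Given $C$, if $\|\lambda\|$ is large enough in terms of $C$, we can choose $M$ with
\begin{equation}\label{e:gap}
a^2\ge C\big(\|\lambda^M\|^2+\|\lambda\|\big).
\end{equation}
To do so, list the numbers $\<\alpha,\lambda\>$ in decreasing order, append $0$, and cut at the first place where the ratio of consecutive terms is below a sufficiently small constant. We derive a contradiction when $C$ is a large uniform constant.

\smallskip
\emph{(a) A family of induced representations.} Let $\tau$ be a representation of $M$ parabolically induced from an irreducible supercuspidal one. Let $\tau_s=\tau\otimes\chi_s$, where $\chi_s$ is the unramified character with $\chi_s(\varpi^\mu)=e^{s(\xi,\mu)}$. Realize $I_{\overline P}(\tau_s)^K$ and $I_P(\tau_s)^K$ on spaces independent of $s$, by restriction to $K_0$. For a family of operators $\Xi(s)$, put
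\[
\deg\Xi=\limsup_{s\to+\infty}s^{-1}\log\|\Xi(s)\|.
\]
The Iwasawa projection of $K_0\varpi^\mu K_0$ lies in the convex hull of $W\mu$. So $\deg T_\mu\le\max_w(\xi,w\mu)$, and this maximum is $(\xi,\mu)$ for dominant $\mu$.

Let $J:I_{\overline P}(\tau_s)\to I_P(\tau_s)$ and $J':I_P(\tau_s)\to I_{\overline P}(\tau_s)$ be the standard intertwining operators. They are regular for large $s$. The product $JJ'$ is a scalar, proportional to a product of factors $\mu_\beta^{-1}$ with $(\xi,\beta^\vee)\ne0$. By \eqref{e:mu}, it has a finite nonzero limit as $s\to+\infty$.

For $y\in\tau^{K_M}$, let $\iota(y)\in I_{\overline P}(\tau_s)^K$ be the function supported on $\overline PK$ with value $y$ at $1$. Let $\ev$ be evaluation at $1$. Normalize measures so that $\ev\,J\iota=1$. The Iwahori factorization of $K$ shows that, for dominant $\mu$, both $\iota$ and $\ev\,J$ intertwine $T_\mu$ with $\delta_P^{1/2}(\varpi^\mu)\tau_s(T^M_\mu)$. Here $T^M_\mu$ is the analogue of $T_\mu$ for $M$. So $\Pi=\iota\,\ev\,J$ is an idempotent commuting with these $T_\mu$, and
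\begin{equation}\label{e:leading}
T_\mu\Pi=\delta_P^{1/2}(\varpi^\mu)\,\iota\,\tau_s(T^M_\mu)\,\ev\,J.
\end{equation}

\smallskip
\emph{(b) Degree bounds.} Let $\omega=\sum_{\alpha\in\Delta\setminus\Delta_M}\omega_\alpha$, and apply the geometric lemma to $I_{\overline P}(\tau_s)_U$. On the part coming from the open cell, $\varpi^\omega$ acts by a scalar $z_0$ of degree $(\xi,\omega)$. On the remaining subquotients, at most $|W|$ in number, it acts by scalars of degrees $(\xi,w\omega)$ with $w\omega\neq\omega$. These degrees are at most $(\xi,\omega)-c_1a$, for a uniform $c_1>0$.

By Step 1, $T_\omega$ is killed by $(x-z_0)p(x)$, where $p$ is monic of uniformly bounded degree $d$ and each root of $p$ is zero or one of the remaining scalars. For large $s$, the $z_0$-eigenspace is the image of $\iota$. Hence $\Pi=p(T_\omega)/p(z_0)$, and
\[
\deg\Pi\le c_0\|\xi\|
\]
for a uniform $c_0>0$.

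The same argument applies to $T_{-\omega}$ on $I_P(\tau_s)$. It uses only that the eigenvalue from the open cell has a different degree from the others. After enlarging $c_0$, it gives $\deg(\ev\,J')\le c_0\|\xi\|$. Since $J'$ commutes with $K_0$, we obtain
\begin{equation}\label{e:degJ}
\deg J'\le c_0\|\xi\|.
\end{equation}

\smallskip
\emph{(c) The leading part of $f$.} Put $t=\|\xi\|^2-(c_0+1)\|\xi\|$ and $S'=\{\mu\in S:(\xi,\mu)>t\}$. Then $\lambda\in S'$. For $\mu\in S'$, the maximality of $\|\lambda\|$ gives
\[
\|\mu-\xi\|^2\le\|\lambda^M\|^2+2(c_0+1)\|\xi\|,\qquad(\xi,\mu)\le\|\xi\|^2+\|\lambda^M\|^2.
\]
If $C$ is large, \eqref{e:gap} implies $\<\alpha,\mu\>\ge a/2\ge n$ for $\alpha\in\Delta\setminus\Delta_M$. After decreasing $c_1$, we may assume that $\mu-j\omega$ is dominant for $j=\lfloor c_1a\rfloor$.

Write $T_\mu=T_{\mu-j\omega}T_\omega^j$ and reduce $x^j$ modulo $p$. The coefficient of $x^i$ in the remainder is homogeneous of degree $j-i$ in the roots of $p$. It follows that
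\[
\deg T_\mu(1-\Pi)\le(\xi,\mu)-(j-d)c_1a+c_0\|\xi\|\le t,
\]
where the last inequality holds by \eqref{e:gap} if $C$ is large.

For $\mu\in S'$, the element $T_\mu$ is invariant under $\overline U(\CO)$ on the left and under $U(\CO)$ on the right. So the part of $f$ supported on $K_0\varpi^{S'}K_0$ can be written as
\[
\sum_{x,y}\sum_g f_{x,y,g}\,x[g]y.
\]
Here $x$ and $y$ run over representatives of $K_0/\overline P(\CO)K$ and $KP(\CO)\backslash K_0$, and $g$ runs over representatives of the $K_M$-double cosets in $M(\CO)\varpi^{S'}M(\CO)$. Put
\[
h_{x,y}=\sum_gf_{x,y,g}\,\delta_P^{1/2}(g)\,e_{K_M}ge_{K_M},\qquad\Xi=\sum_{x,y}x\,\iota\,\tau_s(h_{x,y})\,\ev\,y.
\]
The function $f$ acts by zero on $I_{\overline P}(\tau_s)$. The terms with $\mu\in S\setminus S'$ have degree at most $t$. So \eqref{e:leading} and the estimate above give $\deg(\Xi J)\le t$. Multiplying by $J'$ and using \eqref{e:degJ}, we get $\deg\Xi\le\|\xi\|^2-\|\xi\|$.

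On the other hand, $\Xi$ is the block matrix with entries $\tau_s(h_{x,y})$. Since $\lambda\in S$, some $h_{x,y}$ has a nonzero restriction $h'$ to the set where $\chi_s=e^{s\|\xi\|^2}$. Choose $\tau$ with $\tau(h')\neq0$; none of the constants depends on this choice. Then $\deg\Xi\ge\|\xi\|^2$, a contradiction.
\end{proof}

\subsection{Exponents of elliptic representations}
Let
\[
\Gamma=\{z\in\bC^\times: z^k\in p^{\bZ}\text{ for some }k\ge1\},
\]
a group of rank one. The next lemma is a weak form of Lusztig's conjecture on the parameters of Hecke algebras, for which see \cite{So2}.

\begin{lemma}\label{l:param}
The numbers $a,b$ in \eqref{e:mu} belong to $\Gamma$.
\end{lemma}

\begin{proof}
The factor $\mu_\beta$ is defined inside the Levi subgroup attached to $L$ and $\beta$, and the intertwining integrals are unchanged on restriction to its derived group. So we may assume that $L$ is a maximal Levi subgroup of $G_m$. Write $\rho_X$ for the unramified twists of $\rho$, and choose $K$ with $\rho^{K_L}\neq0$. Let $\omega=\omega_\alpha$ be central in $L$. We may assume that $\varpi^\omega$ acts on $\rho_X$ by $\pm X^k$, with $k>0$ and a fixed sign.

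The Bernstein block of $\rho$ has one discrete series representation $\delta_{X_0}$ for each pole $X_0\in\{a,-b\}$ with $|X_0|<1$, and its normalized Jacquet module is $\rho_{X_0}$ \cite{Si1,Si2}. Use a Haar measure that is rational on compact open subgroups. For $f$ in this block, the Plancherel formula reads
\[
f(1)=\oint_{|X|=1}\tr I_{P_\alpha}(\rho_X)(f)\,\nu(X)\frac{dX}{2\pi iX}+\sum_{X_0}d(\delta_{X_0})\tr\delta_{X_0}(f),
\]
where $\nu$ is a nonzero multiple of \eqref{e:mu}. Let $R_0,R_a,R_{-b}$ be the residues of $\nu(X)dX/X$ at $0,a,-b$; the last one is zero if $b=1$.

Take $f=zT_\omega^j$, where $z\in\bC[X+X^{-1}]$ is viewed in the center of the block. For large $j$ we have $f(1)=0$. The traces of $T_\omega^j$ are read off from the Jacquet modules. Using $\nu(X)=\nu(X^{-1})$, we obtain
\[
\sum_{X_0}z(X_0)X_0^{kj}\big(2R_{X_0}+d(\delta_{X_0})\big)=0.
\]
Hence $R_{X_0}=-d(\delta_{X_0})/2$. A formal degree is the value at $1$ of the Euler--Poincar\'e function \cite[III.4]{SS}, so it is rational. Thus $R_a,R_{-b}\in\bQ$.

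Next let $f$ be the component of $e_K$ in the block. Then $f(1)$ is the value at $1$ of the Hattori--Stallings rank of a finitely generated projective module. The rational Grothendieck group of such modules is spanned by representations induced from compact open subgroups \cite[Corollary 4.22]{Da}. So $f(1)\in\bQ$. The Plancherel formula now gives $R_0+R_a+R_{-b}\in\bQ$, whence $R_0\in\bQ$. A direct computation gives $R_0\ne0$ and
\[
\frac{R_a}{R_0}=\frac a{a+b}-\frac1{1+ab},\qquad\frac{R_{-b}}{R_0}=\frac b{a+b}-\frac1{1+ab}.
\]
Adding these equations shows that $ab\in\bQ$, and then $a/b\in\bQ$. Therefore $a^2,b^2\in\bQ$.

It remains to show that each $X_0$ is a unit at every prime $\ell\neq p$. Let $\Lambda\subset G_m$ be a torsion-free cocompact lattice \cite{BH}. The Euler--Poincar\'e function of $\delta=\delta_{X_0}$ is supported on compact elements. So its trace on $C^\infty(\Lambda\backslash G_m)$ is $\vol(\Lambda\backslash G_m)d(\delta)\neq0$. Some irreducible summand $\pi$ of this space therefore has $\EP(\delta,\pi)\ne0$, and so has cuspidal support $\rho_{X_0}$.

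Identify $\bC$ with $\overline\bQ_\ell$. The integer-valued functions on $\Lambda\backslash G_m$ show that $\pi$ is integral. An irreducible $\overline\bQ_\ell$-representation is integral if and only if its cuspidal support is \cite[Corollary 1.6]{DHKM}. So the central character of $\rho_{X_0}$ takes unit values, and $X_0$ is a unit.
\end{proof}

\begin{proposition}\label{p:exponents}
All exponents of an irreducible tempered $\sigma$-elliptic representation belong to $\Gamma$.
\end{proposition}

\begin{proof}
Let $V\subset I_P(\delta)$, where $\delta$ is a unitary discrete series representation of $M$. Let $W'$ be the group generated by the elements $w\in N_{G_m}(M)/M$ with $w\delta\cong\delta$ or $w\delta\cong\delta^\sigma$. Write $X_M$ for the lattice of central coweights of $M$.

Suppose that $W'$ fixes a nonzero vector of $X_M$. The centralizer of this vector is a proper Levi subgroup $M'$. By Harish-Chandra's commuting algebra theorem \cite[5.5.3]{Si1}, all homomorphisms from $I_P(\delta)$ to itself or to $I_P(\delta^\sigma)$ are combinations of normalized intertwining operators attached to elements of $W'$. For a suitable choice of $P$, they are therefore induced from $M'$. It follows that $\wti V=I_{P'}(\wti V_1)$ for a $\sigma$-stable irreducible representation $V_1$ of $M'$.

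Unramified characters $\chi$ of $M'$ are fixed by $\sigma$. The characters of the finite groups $\mathsf P_c(\bF_{q^m})\rtimes\operatorname{Gal}(F_m/F)$ on the fixed vectors of $I_{P'}(\wti V_1\otimes\chi)$ vary continuously with $\chi$, so they are constant. Hence
\[
\EP(\wti V,\wti V)=\EP\big(\wti V,I_{P'}(\wti V_1\otimes\chi)\big).
\]
For generic $\chi$ the cuspidal supports differ, and the right side is zero. This contradicts ellipticity.

So $\sum_{w\in W'}w\lambda=0$ for all $\lambda\in X_M$. Since $\sigma$ fixes $\varpi^\lambda$, the restriction of the central character of $\delta$ to $\varpi^{X_M}$ is $W'$-invariant. It therefore has finite order.

Let $(L,\rho)$ be the cuspidal support of $\delta$. The space $X_L\otimes\bQ$ is spanned by $X_M$ and the coroots $\beta^\vee$ with $\mu_\beta(\rho)=\infty$. By Lemma \ref{l:param}, the central character of $\rho$ maps $\varpi^{X_L}$ into $\Gamma$. Each exponent of $V$ is such a value multiplied by a power of $q^{1/2}$.
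\end{proof}

\section{Twisted characters in families}

From now on $r$ is fixed and $n=r+2$. Every irreducible representation of depth at most $r$ then has nonzero $K$-fixed vectors.

\subsection{Geometric families}
Let $\Sigma\subset\breve G$ be bounded and $\breve K_0$-biinvariant. Then $\Sigma/\breve K_j$ is a constructible subset of a perfect scheme, perfectly of finite type over $\bF_q$, with Frobenius $\sigma$ \cite{Zh,BS}. Its set of $\bF_{q^m}$-points is $(\Sigma\cap G_m)/K_j$. Multiplication and inversion define morphisms between such spaces once the level in the source is deep enough. We call these spaces, their products and their constructible subsets \emph{varieties}.

Fix an isomorphism $\overline\bQ_\ell\cong\bC$. A \emph{geometric family} on a variety $X$ is a sequence of functions $\psi_m$ on $X(\bF_{q^m})$, defined for $m$ sufficiently divisible, that is given by a fixed linear combination of trace functions of constructible $\ell$-adic sheaves. Geometric families are stable under sums, products, pullback and summation along fibers. On a point they have the form $\sum_ic_i\beta_i^m$.

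\begin{lemma}\label{l:geometric}
For $\Sigma$ as above, there are real-valued geometric families $\psi_1,\dots,\psi_e$ on $\Sigma/\breve K_n$ with the following property. For $m$ sufficiently divisible, the $\psi_{i,m}$ are $K$-biinvariant, and their span contains the function
\[
g\longmapsto\tr([g]\sigma\mid\wti V),\qquad g\in\Sigma\cap G_m,
\]
for every $\wti V$ of finite length.
\end{lemma}

\begin{proof}
Only finitely many $\sigma$-conjugacy classes of $\breve G$ meet $\Sigma$. Each contains an element $b=\varpi^\lambda\dot w$, with $\dot w$ in the finite Tits group \cite[7.2]{GHKR}. Then $\sigma(b)=b$, and $b^s=\varpi^\nu$ for some $s\ge1$ and some coweight $\nu$.

Let $J=\{j\in\breve G:j^{-1}b\sigma(j)=b\}$. It is the group of $F$-points of a reductive group and it centralizes $\nu$. Hence $\sigma^s$ acts trivially on $J$. By the finiteness theorem of Rapoport and Zink \cite{RZ}, there is a bounded $\breve K_0$-biinvariant set $Y$ such that
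\[
\{x\in\breve G:x^{-1}b\sigma(x)\in\Sigma\}\subset JY.
\]
Define $\kappa(x)=\vol\{j\in J:jx\in Y\}^{-1}$ on $Y$, and extend it by zero. Then $\int_J\kappa(jx)\,dj=1$ for $x\in JY$. The compact set $J\cap YY^{-1}$ is a finite union of cosets $(J\cap\breve K_0)j$. So $\kappa$ is a constructible $\sigma^s$-invariant function on $Y/\breve K_0$.

Let $s\mid m$. For $\gamma\in J$, the set $X(\gamma)=\{x\in\breve G:\gamma\sigma^m(x)=x\}$ is either empty or a coset $yG_m$. For a function $f$ on $(\Sigma\cap G_m)/K$, extended by zero, put
\[
\Phi_f(\gamma)=\int_{X(\gamma)}\kappa(x)f(x^{-1}b\sigma(x))\,dx.
\]
Let $g_0=y^{-1}b\sigma(y)\in G_m$ be strongly regular for twisted conjugacy. Then $\gamma=y\sigma^m(y)^{-1}$ lies in $J$, and conjugation by $y$ identifies the twisted centralizer of $g_0$ with the centralizer $J_\gamma$. Inserting $\int_J\kappa(jx)\,dj=1$, we can write the twisted orbital integral of $f$ at $g_0$ as
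\[
\int_{J_\gamma\backslash X(\gamma)}f(x^{-1}b\sigma(x))\,dx=\int_{J/J_\gamma}\Phi_f(j\gamma j^{-1})\,dj.
\]
So if $\Phi_f=0$ for all the elements $b$, then every twisted character kills $f$, by Theorem \ref{t:density}(1). By linear algebra, the function in the lemma is a combination of the functions $g\mapsto\Phi_{1_{gK}}(\gamma)$.

Choose $n'$ so that $x^{-1}b\sigma(x)\breve K_n$ depends only on $x\breve K_{n'}$ for $x\in Y$. By Lang's theorem, $\Phi_{1_{gK}}(\gamma)=\vol(K_{n'})\,\psi_{\gamma,m}(g)$, where
\[
\psi_{\gamma,m}(g)=\sum_x\kappa(x),
\]
and the sum is over the fixed points $x\in Y/\breve K_{n'}$ of $\gamma\sigma^m$ with $x^{-1}b\sigma(x)\in g\breve K_n$. This function is invariant under twisted conjugation by $K_0$, hence is $K$-biinvariant. It vanishes unless $\gamma\in YY^{-1}$. It depends only on the class of $\gamma$ modulo an open subgroup of $J$ acting trivially on $Y/\breve K_{n'}$. So finitely many elements $\gamma$, independent of $m$, suffice.

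It remains to see that $\psi_\gamma$ is geometric. If it is nonzero for some $m$, there is $x\in Y\cap X(\gamma)$. Then $\gamma^kx=\sigma^{-mk}(x)\in Y$ for all $k$, so $\gamma$ is compact. For every multiple $m$ of $s$, the fixed points lie in the variety $(\bigcap_k\gamma^kY)/\breve K_{n'}$. On this variety $\gamma$ has finite order and commutes with $\sigma^s$.

At a fixed point we have $\kappa(\gamma x)=\kappa(\sigma^{-m}x)=\kappa(x)$. So we may replace $\kappa$ by its average under $\gamma$, and cut the variety into $\gamma$-stable pieces on which it is constant. On each piece, the Lefschetz formula expresses the count as the trace of $\gamma\sigma^m$ on the compactly supported cohomology of the fiber over $g$. Decomposing this cohomology into eigenspaces of $\gamma$ completes the proof.
\end{proof}

\subsection{Translation operators}
The operators below are an elementary version of the asymptotic torus action in \cite{BK}. Let $\CH(R)$ be the span of the basis elements $k_1T_\lambda k_2$ with $\<\alpha,\lambda\>\le R$ for all $\alpha\in\Delta$. Let $\CH_\alpha(R)$ be the span of those with $\<\alpha,\lambda\>\ge R$.

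\begin{lemma}\label{l:translation}
\begin{enumerate}
\item For $N\ge n$, the rule $D_\alpha(k_1T_\lambda k_2)=k_1T_{\lambda+\omega_\alpha}k_2$ defines a bijection from the basis of $\CH_\alpha(N)$ to the basis of $\CH_\alpha(N+\<\alpha,\omega_\alpha\>)$.
\item For each $R$ there is a uniform $R'$ such that, if $N\ge n$, $x\in\CH(R)$ and $y\in\CH_\alpha(N+R')$, then $xy,yx\in\CH_\alpha(N)$ and
\[
D_\alpha(xy)=xD_\alpha(y),\qquad D_\alpha(yx)=D_\alpha(y)x.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P_\alpha=MU$ and suppose $\<\alpha,\lambda\>\ge n$. The group $K_0\cap\varpi^\lambda K_0\varpi^{-\lambda}$ has an Iwahori factorization relative to $P_\alpha$. Hence the stabilizer of $T_\lambda$ in $K_0\times K_0$ is generated by $K\times K$, by $\overline U(\CO)\times U(\CO)$, and by the pairs $(l,\varpi^{-\lambda}l\varpi^\lambda)$ lying in $M(\CO)^2$. This group is unchanged when $\omega_\alpha$ is added to $\lambda$, which proves (1).

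For (2), we may take $x=[g]$ and $y=T_\lambda$. Then $xy$ is the average of $[gk\varpi^\lambda]$ over $k\in K$. Write $gk=k'l\bar u$, with $k'\in K_0$ and with $l\in M$ and $\bar u\in\overline U$ uniformly bounded. If $R'$ is large, then $\varpi^{-\lambda}\bar u\varpi^\lambda\in K$.

Also $l\varpi^\lambda=l_1\varpi^\mu l_2$, where $l_i\in M(\CO)$ and $\mu$ is $M$-dominant and at uniformly bounded distance from $\lambda$. If $R'$ is large, $\mu$ is dominant and $\<\alpha,\mu\>\ge N$. Thus $[gk\varpi^\lambda]=k'l_1T_\mu l_2$. The same identity holds with $\lambda+\omega_\alpha$ and $\mu+\omega_\alpha$, because $\omega_\alpha$ is central in $M$. The product $yx$ is treated in the same way, using $G_m=UMK_0$.
\end{proof}

Let $p_\alpha$, for $\alpha\in\Delta$, be monic polynomials of degrees $d_\alpha\le|W|$. For $N\ge n$, put
\[
\CI(N)=\sum_\alpha p_\alpha(D_\alpha)\CH_\alpha(N).
\]
Let $d_*=(|W|+1)\max_\alpha\<\alpha,\omega_\alpha\>$.

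\begin{lemma}\label{l:division}
If $R\ge N+d_*$, then $\CH=\CH(R)+\CI(N)$. The space $\CH(R)\cap\CI(N)$ is spanned by the elements $p_\alpha(D_\alpha)y$, where $y$ is a basis element of $\CH_\alpha(N)$ with $D_\alpha^{d_\alpha}y\in\CH(R)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:translation}(1), $\CH$ is the direct sum of the free modules $\bC[D_\alpha:\<\alpha,\lambda\>\ge N]\,y$. Here $y=k_1T_\lambda k_2$ runs over the basis elements with $\<\alpha,\lambda\><N+\<\alpha,\omega_\alpha\>$ for all $\alpha$. In each summand, $\CI(N)$ is the ideal generated by the $p_\alpha(D_\alpha)$, and $\CH(R)$ is given by a bound of at least $|W|$ on the degree in each variable. Both claims follow by division with remainder.
\end{proof}

\subsection{Equations for irreducible characters}
Fix a nonzero $v\in\overline R(G)^r_\el$ and polynomials $p_\alpha$ as above. Choose uniform constants, independent of the $p_\alpha$, in the following order.
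\begin{itemize}
\item Choose $N_0$ so that \eqref{e:stab} holds with exponent $N_0$ for each $\omega_\alpha$. Put $y_\alpha=T_\alpha^{N_0}p_\alpha(T_\alpha)$.
\item Choose $N\ge n$ with $N\ge N_0\<\alpha,\omega_\alpha\>$ for all $\alpha$. Then $\CI(N)$ lies in the two-sided ideal generated by the $y_\alpha$.
\item Choose $R_0$ so that $\CH(R_0)$ generates $\CH$ and contains the $y_\alpha$. Let $R_0'$ be given by Lemma \ref{l:translation}(2), and put $R_1=N+R_0'+d_*$.
\item Let $\Lambda$ be the finite set of dominant $\lambda$ with $\<\alpha,\lambda\>\le(N_0+|W|)^2\<\alpha,\omega_\alpha\>$ for all $\alpha$.
\item Choose $R\ge R_1$ so large that $\CH(R)$ contains all arguments of $\varphi$ in (E2)--(E4) below.
\end{itemize}
For $t=(t_\lambda)\in\bC^\Lambda$, define elements of $\CH\otimes\CH$ by
\[
\Omega_\lambda=\sum_{k_1,k_2\in K_0/K}k_1T_\lambda k_2\otimes k_2^{-1}T_{-\lambda}k_1^{-1},\qquad\sum_ia_i\otimes b_i=\sum_{\lambda\in\Lambda}t_\lambda\Omega_\lambda.
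\]
Consider the following equations in $t$ and in a linear form $\varphi$ on $\CH(R)$.
\begin{enumerate}
\item[(E1)] $\varphi(p_\alpha(D_\alpha)y)=0$ for all $\alpha$ and all basis elements $y\in\CH_\alpha(N)$ with $D_\alpha^{d_\alpha}y\in\CH(R)$.
\item[(E2)] $\varphi(xy)=\varphi(y\sigma(x))$ and $\varphi(y_\alpha y)=0$ for all $x\in\CH(R_0)$, $y\in\CH(R_1)$ and $\alpha\in\Delta$.
\item[(E3)] For all $x,y,z\in\CH(R_1)$,
\begin{gather*}
\sum_i\varphi(xza_i)\varphi(b_iy)=\sum_i\varphi(xa_i)\varphi(b_izy),\qquad\sum_i\varphi(a_ib_iy)=\varphi(y),\\
\sum_i\varphi(a_ixb_iy)\varphi(z)=\sum_i\varphi(a_ixb_iz)\varphi(y).
\end{gather*}
\item[(E4)] For all $\theta$ in a fixed basis of $\CC(G)^r$,
\[
\sum_c\frac{(-1)^{\dim c}}{|\mathsf P_c(\bF_{q^m})|}\sum_{g\in\mathsf P_c(\bF_{q^m})}\overline{\theta_c(\CN_mg)}\,\varphi(g\,e_{P_{c,r+}})=\EP(\theta,v).
\]
\end{enumerate}
The use of (E1) and (E2) to extend a truncated trace is in the spirit of flat extensions of moment matrices \cite{CF}.

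\begin{proposition}\label{p:equations}
\begin{enumerate}
\item If {\rm(E1)--(E4)} have a solution, then $G_m$ has a $\sigma$-stable irreducible representation $V$ of depth at most $r$ such that $\Sh_m\wti V\in\bC^\times v$ and every $\alpha$-exponent of $V$ is a root of $p_\alpha$.
\item Let $V$ be $\sigma$-stable, irreducible and tempered of depth at most $r$, with $\Sh_m\wti V\in\bC^\times v$. Let $p_\alpha$ be the minimal polynomial of $\varpi^{\omega_\alpha}$ on $V_{U_\alpha}$. Then {\rm(E1)--(E4)} have a solution in which $\varphi$ is a multiple of the twisted character of $\wti V$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By (E1) and Lemma \ref{l:division}, $\varphi$ extends uniquely to a linear form on $\CH$ that kills $\CI(N)$. Let $x\in\CH(R_0)$. By Lemma \ref{l:translation}(2), the linear forms
\[
y\mapsto\varphi(xy)-\varphi(y\sigma(x))\qquad\text{and}\qquad y\mapsto\varphi(y_\alpha y)
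\]
kill $\CI(N+R_0')$. They kill $\CH(R_1)$ by (E2), so they are zero by Lemma \ref{l:division}. Since $\CH(R_0)$ generates $\CH$, we conclude that
\begin{equation}\label{e:trace}
\varphi(xy)=\varphi(y\sigma(x))\quad\text{for all }x,y\in\CH.
\end{equation}

It follows that $\mathfrak n=\{x:\varphi(x\CH)=0\}=\{x:\varphi(\CH x)=0\}$ is a $\sigma$-stable two-sided ideal. It contains the $y_\alpha$, and hence $\CI(N)$. So the algebra $\mathcal B=\CH/\mathfrak n$ is spanned by the image of $\CH(R_1)$. It is nonzero by (E4), and the pairing $\varphi(xy)$ is nondegenerate on it. Thus (E3) says that, for all $x,z\in\mathcal B$,
\[
\sum_iza_i\otimes b_i=\sum_ia_i\otimes b_iz,\qquad\sum_ia_ib_i=1,\qquad\sum_ia_ixb_i\in\bC\cdot1.
\]
The first two identities say that $\mathcal B$ has a separability element, so $\mathcal B$ is semisimple. For central $x$, the last two give $x\in\bC\cdot1$. Hence $\mathcal B=\End(V^K)$ for an irreducible representation $V$.

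This representation is $\sigma$-stable because $\mathfrak n$ is. By \eqref{e:trace}, $\varphi$ is a nonzero multiple of its twisted character. By (E4), some $V^{P_{c,r+}}$ is nonzero and $\Sh_m\wti V\in\bC^\times v$. The assertion about exponents holds because $y_\alpha$ kills $V^K$.

\smallskip
(2) Scale the twisted character so that (E4) holds. By \eqref{e:stab}, the $y_\alpha$ kill $V^K$. This gives (E1) and (E2).

Let $\Omega=\sum_{i,j}e_{ij}\otimes e_{ji}$, where the $e_{ij}$ are matrix units in $\End(V^K)$. The element $\Omega/\dim V^K$ satisfies the three identities displayed above. So it suffices to show that $\Omega$ is a combination of the images of the $\Omega_\lambda$ with $\lambda\in\Lambda$.

Kazhdan and Yom Din \cite[Theorem 1.7]{KY} prove the following for every irreducible tempered $V$. There are an integer $d\ge0$ and a constant $C>0$ such that, for all smooth vectors $v_i$,
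\[
\lim_{u\to\infty}u^{-d}\int_{G_m^{<u}}\<gv_1,v_2\>\overline{\<gv_3,v_4\>}\,dg=C\<v_1,v_3\>\overline{\<v_2,v_4\>},
\]
where the $G_m^{<u}$ are relatively compact balls. In other words, $\Omega$ is a limit of linear combinations of the operators $[g]\otimes[g^{-1}]$ on $V^K\otimes V^K$. This space is finite dimensional, so $\Omega$ is itself such a combination.

The element $\Omega$ is invariant under the maps $a\otimes b\mapsto k_1ak_2\otimes k_2^{-1}bk_1^{-1}$ for $k_i\in K_0$. Averaging shows that it is a combination of the images of the $\Omega_\lambda$ with $\lambda$ dominant.

Finally, $T_{\omega_\alpha}$ and its adjoint $T_{-\omega_\alpha}$ satisfy monic polynomials of degree at most $N_0+|W|$ on $V^K$. Their tensor product therefore satisfies one of degree at most $(N_0+|W|)^2$. The map $\lambda\mapsto T_\lambda\otimes T_{-\lambda}$ is multiplicative on dominant coweights. So the coweights in $\Lambda$ suffice.
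\end{proof}

Now fix $v$ and the degrees $d_\alpha$. Write $p_\alpha(x)=\prod_j(x-z_{\alpha,j})$, where $z=(z_{\alpha,j})$ lies in the torus $\mathbb T'=\prod_\alpha(\bC^\times)^{d_\alpha}$. Apply Lemma \ref{l:geometric} to the bounded set that supports $\CH(R)$, and view each $\psi_{i,m}$ as a linear form on $\CH(R)$.

\begin{proposition}\label{p:constructible}
There are a torus $\mathbb T=(\bC^\times)^s$, a point $\beta\in\mathbb T$ with first coordinate $q$, and a constructible set $Z\subset\mathbb T\times\mathbb T'$ with the following property. For $m$ sufficiently divisible and all $z\in\mathbb T'$, we have $(\beta^m,z)\in Z$ if and only if {\rm(E1)--(E4)} have a solution with $\varphi$ in the span of the $\psi_{i,m}$.
\end{proposition}

\begin{proof}
Write $\varphi=\sum u_i\psi_{i,m}$. It is enough to impose (E1)--(E3) when the variables $x,y,z$ occurring there are of the form $[g]$, with $g$ in a fixed bounded set. A product of such elements is an average of elements $[g_1k_1g_2k_2\cdots]$, where the $k_i$ run over $K/K_{n'}$ for a uniform $n'$. Hence each equation in (E1)--(E3) has the form
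\[
\sum_jQ_j(u,t,z)\,\phi_{j,m}(x)=0\quad\text{for all }x\in X(\bF_{q^m}).
\]
Here $X$ is a fixed variety, the $Q_j$ are finitely many fixed polynomials, and the $\phi_j$ are real-valued geometric families.

A combination of real vectors vanishes if and only if it is orthogonal to each of them. So this condition is equivalent to the finitely many equations
\[
\sum_jQ_j(u,t,z)\sum_{x\in X(\bF_{q^m})}\phi_{j,m}(x)\phi_{k,m}(x)=0\quad\text{for all }k.
\]
The inner sums are geometric families on a point.

The functions $g\mapsto\overline{\theta_c(\CN_mg)}$ are also geometric, since $\CN_mg$ is the Frobenius class at $g$ of the Lang covering of $\mathsf P_c$. After clearing denominators, the coefficients of (E4) are therefore geometric families on a point too.

Choose $\beta$ so that all these finitely many coefficients are linear combinations of the coordinates of $\beta^m$. We obtain a fixed system of polynomial equations in $(\beta^m,z,u,t)$. Projecting away $u$ and $t$ gives a constructible set $Z$, by Chevalley's theorem.
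\end{proof}

\section{Almost characters}

\subsection{Proof of the main theorem}
We use two diophantine results. Laurent's theorem \cite{La} says that the Zariski closure of any subset of a finite rank subgroup of a complex torus is a finite union of cosets of subtori. The Skolem--Mahler--Lech theorem says that, for a closed subvariety $Y\subset\mathbb T$, the set $\{m\ge1:\beta^m\in Y\}$ is the union of a finite set and finitely many arithmetic progressions.

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) By Proposition \ref{p:finite}, only finitely many lines occur. So it suffices to prove the following: if a line $\bC v$ belongs to $\CA^r_{m_k}$ for an increasing sequence with $k!\mid m_k$, then it belongs to $\CA^r_m$ for all sufficiently divisible $m$.

Let $V_k$ be a tempered representation of $G_{m_k}$ giving this line. After passing to a subsequence, the minimal polynomials of $\varpi^{\omega_\alpha}$ on $(V_k)_{U_\alpha}$ have degrees $d_\alpha$ independent of $k$. Let $z_k\in\mathbb T'$ list their roots. By Proposition \ref{p:equations}(2), Lemma \ref{l:geometric} and Proposition \ref{p:constructible}, the points $x_k=(\beta^{m_k},z_k)$ lie in $Z$ for large $k$. They also lie in the region
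\[
\mathcal T=\{(y,z)\in\mathbb T\times\mathbb T':|z_{\alpha,j}|\le|y_1|^{-h_\alpha}\text{ for all }\alpha,j\}.
\]

By Proposition \ref{p:exponents}, the $x_k$ belong to a subgroup of finite rank. By Laurent's theorem, we may pass to a subsequence whose Zariski closure is a coset $C$ of a subtorus. The constructible set $Z\cap C$ is dense in $C$, so it contains a dense open subset $C^\circ$.

Let $H$ be the Zariski closure of the group generated by $\beta$, and $H^0$ its identity component. Discarding finitely many terms, we have $\beta^{m_k}\in H^0$ for all $k$. The closure of the powers $\beta^m$ along any arithmetic progression is a union of components of $H$. So, by the Skolem--Mahler--Lech theorem, a proper closed subset of $H^0$ contains only finitely many $\beta^m$.

It follows that $C$ projects onto $H^0$, and that the image of $C^\circ$ contains all but finitely many of the powers $\beta^m$ lying in $H^0$. Thus, for $m$ sufficiently divisible, the fiber $C_m$ of $C$ over $\beta^m$ meets $C^\circ$. We may also assume that $m\ge m_1$.

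Let $\Log$ denote the map taking logarithms of absolute values of all coordinates. Then $\Log C$ is an affine subspace, and $\mathcal T$ is the inverse image of a convex set. Choose $k$ with $m_k>m$. Since $\Log\beta^m=m\Log\beta$, some point $w$ of the segment from $\Log x_1$ to $\Log x_k$ lies over $\Log\beta^m$.

Let $C'$ be a component of $C_m$ meeting $C^\circ$. It is a coset of a subtorus, and $\Log C'$ is the whole fiber of $\Log C$ over $\Log\beta^m$. The set $C'\cap\Log^{-1}(w)$ is therefore a coset of the maximal compact subgroup of that subtorus. It is Zariski dense in $C'$, so it meets $C^\circ$. We have found a point $(\beta^m,z)\in Z\cap\mathcal T$.

Proposition \ref{p:equations}(1) now gives a $\sigma$-stable irreducible representation $V$ of $G_m$, of depth at most $r$, with $\Sh_m\wti V\in\bC^\times v$ and with exponents among the $z_{\alpha,j}$. It is tempered by \eqref{e:casselman}. Hence $\bC v\in\CA_m^r$.

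For square integrable representations, use strict inequalities in the definition of $\mathcal T$. For supercuspidal ones, all $d_\alpha$ are zero, so $V$ is supercuspidal.

\smallskip
(2) Finiteness is Proposition \ref{p:finite}. The tempered twisted characters span $\CC(G_m\sigma)^r$, so the lines span $\overline R(G)^r_\el$ by Theorem \ref{t:isometry}. If $V$ is square integrable and $V'$ is tempered, then $\Ext^i(V,V')=0$ for $i>0$ \cite{Me,OS}. By \eqref{e:Ext}, $\wti V$ has norm one and is orthogonal to $\wti V'$ whenever $V'\not\cong V$.

\smallskip
(3) We use the familiar Galois argument for the twisting operator of a finite group; compare \cite{DM,Kaw}. Let $m$ be divisible by the exponents of all the groups $\mathsf P_c(\bF_q)$. Let $\tau$ be an automorphism of $\bQ^{\rm ab}$ that acts on the $m^2$-th roots of unity by $\zeta\mapsto\zeta^{1+m}$.

Let $g=x^{-1}\sigma(x)\in\mathsf P_c(\bF_{q^m})$ and $\gamma=\sigma^m(x)x^{-1}$. In the semidirect product with $\operatorname{Gal}(F_m/F)$ we have $(g\sigma)^m=x^{-1}\gamma x$. So $g\sigma$ has order dividing $m^2$.

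Write $\gamma=y^{-1}\sigma(y)$. Then $(g\sigma)^{1+m}=g'\sigma$ with $g'=(yx)^{-1}\sigma(yx)$. Since $\sigma^m(y)=y\gamma^m=y$, we get $\CN_m(g')=y\gamma y^{-1}=\CN_1(\gamma)$. Therefore
\[
\Sh_1^{-1}\Sh_m(\res\,\wti V)=\tau\big(\Sh_m(\res\,\wti V)\big).
\]
The space $\CC(G)^r$ and the radical of $\EP$ on it are defined over $\bQ^{\rm ab}$ and stable under $\tau$. Each of the finitely many lines in $\CA^r$ has a generator with values in a fixed cyclotomic field. For $m$ sufficiently divisible, $\tau$ is trivial on that field. So $\tau$ preserves each line, and therefore so does $\Sh_1$.
\end{proof}

Representations of depth greater than $r$ are orthogonal to those of depth at most $r$. So, for $r\le r'$, the set $\CA^r$ consists of the lines of $\CA^{r'}$ contained in $\overline R(G)^r_\el$, and the remaining lines are orthogonal to this space.

\begin{definition}
An \emph{elliptic almost character} of $G$ is a unit vector $R$ on a line of $\bigcup_r\CA^r$, taken up to a scalar of absolute value one. The \emph{elliptic nonabelian Fourier transform} is the matrix $\{\pi,R\}=\EP(\pi,R)$, where $\pi$ runs over the irreducible elliptic tempered representations of $G$.
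\end{definition}

By the preceding remark, this matrix is block diagonal with finite blocks. Parts (1) and (2) of the theorem, and the orthonormality shown in the proof of (2), also give the following.

\begin{corollary}\label{c:bij}
For $m,m'$ sufficiently divisible, there is a unique bijection $V\leftrightarrow V'$ between the $\sigma$-stable irreducible square integrable representations of depth at most $r$ of $G_m$ and of $G_{m'}$ such that $\Sh_m\wti V$ and $\Sh_{m'}\wti V'$ are proportional. It preserves supercuspidality.
\end{corollary}

\subsection{Unipotent representations}
Let $G$ be simple. For a finite reductive group, let $\FT$ be the linear map taking each unipotent character to the almost character with the same label in \cite{Lu}. This is the transform used in \cite{CO}, except that it includes Lusztig's signs on the exceptional families of types $E_7$ and $E_8$.

In depth zero, projecting the vertex components of $\res$ onto the cuspidal class functions gives an isometry $\res_\el$ on $\overline R(G)^0_\el$ \cite[1.9]{MW}. The transform of \cite{CO} is defined on the unipotent part by
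\[
\res_\el\circ\FT^\vee_{u,\el}=\FT\circ\res_\el.
\]

Let $V$ be an irreducible tempered representation of $G$ with Iwahori-fixed vectors. By scaling \cite{So}, its module over the Iwahori--Hecke algebra deforms continuously through irreducible tempered modules for the parameters $q^\epsilon$, $\epsilon>0$. At $\epsilon=m$ we obtain a representation $V_m$ of $G_m$. Since $\sigma$ acts trivially on the Iwahori--Hecke algebra, $V_m$ has a unique extension $\wti V_m$ in which $\sigma$ acts trivially on the Iwahori-fixed vectors.

\begin{proposition}\label{p:unip}
For $m$ sufficiently divisible, $\Sh_m(\wti V_m)=\FT^\vee_{u,\el}(V)$.
\end{proposition}

\begin{proof}
Take $r=0$. The space $V_m^{P_{c,0+}}$ is a sum of unipotent principal series representations $\rho_{E,m}$, indexed by irreducible representations $E$ of the Weyl group of $\mathsf P_c$. The multiplicities are those for the finite Hecke algebra, so by continuity they do not depend on $m$.

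On each summand, $\sigma$ acts by the extension $\wti\rho_{E,m}$ that is trivial on the Borel-fixed vectors. By the theorem of Asai, Digne--Michel and Lusztig (see \cite{DM} and \cite[Chapter 2]{Lu}), $\Sh_m\wti\rho_{E,m}$ is the almost character $R_E=\FT(\rho_{E,1})$ for $m$ sufficiently divisible. By \eqref{e:diagram}, it follows that $\res_\el(\Sh_m\wti V_m)=\FT(\res_\el V)$.
\end{proof}

For $G_2$, the final theorem of \cite{CO} therefore describes these almost characters in terms of Langlands parameters. They are the Steinberg character and four rows of Lusztig's Fourier matrix for $S_3$.

\subsection{The group $SL(2)$}\label{s:SL2}
Let $\theta$ be a character of the nonsplit torus of $SL(2,\bF_q)$ with $\theta^2\neq1$. Let $\pi^+$ be compactly induced from the corresponding cuspidal representation of the standard maximal compact subgroup. Let $\pi^-$ be its conjugate by $t=\operatorname{diag}(\varpi,1)$. These two representations form an L-packet.

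For $m$ even the torus splits, and composing $\theta$ with the norm gives a character of $\bF_{q^m}^\times$ that is inverted by $\sigma$. Extend it to characters $\chi_\pm$ of $F_m^\times$ by $\chi_\pm(\varpi)=\pm1$. The representations $I_B(\chi_\pm)$ are irreducible, tempered and $\sigma$-stable, and they have different cuspidal supports.

For $m$ sufficiently divisible, their twisted characters descend at each vertex to a nonzero multiple of the cuspidal character attached to $\theta$. So they define two orthogonal lines in $\bC\pi^+\oplus\bC\pi^-$. Conjugation by $t$ commutes with $\Sh_m$ and preserves each $I_B(\chi_\pm)$, so it preserves both lines. The almost characters are therefore
\[
\frac1{\sqrt2}(\pi^++\pi^-)\qquad\text{and}\qquad\frac1{\sqrt2}(\pi^+-\pi^-).
\]
These are the stable and the endoscopic characters of the packet. Descent on the two parahoric subgroups separately would only single out $\pi^+$ and $\pi^-$. The two combinations come from irreducibility over $F_m$.

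\begin{thebibliography}{DHKM}

\bibitem[AGKS]{AGKS} A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag, \emph{Effective results in representation theory of reductive groups over local fields}, arXiv:2611.04659.

\bibitem[ACR]{ACR} A.-M. Aubert, D. Ciubotaru, B. Romano, \emph{A nonabelian Fourier transform for tempered unipotent representations}, arXiv:2106.13969.

\bibitem[ACR2]{ACR2} A.-M. Aubert, D. Ciubotaru, B. Romano, \emph{A nonabelian Fourier transform for tempered unipotent representations, II}, arXiv:2606.14485.

\bibitem[BC]{BC} R. Bezrukavnikov, C. Chan, \emph{Generic character sheaves on parahoric subgroups}, preprint, 2024.

\bibitem[BK]{BK} R. Bezrukavnikov, D. Kazhdan, \emph{Geometry of second adjointness for $p$-adic groups}, Represent. Theory 19 (2015).

\bibitem[BV]{BV} R. Bezrukavnikov, Y. Varshavsky, \emph{Affine Springer fibers and depth zero L-packets}, preprint, 2021.

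\bibitem[BS]{BS} B. Bhatt, P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[BH]{BH} A. Borel, G. Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. 298 (1978).

\bibitem[Ci]{Ci} D. Ciubotaru, \emph{The nonabelian Fourier transform for elliptic unipotent representations of exceptional $p$-adic groups}, preprint, 2020.

\bibitem[CO]{CO} D. Ciubotaru, E. Opdam, \emph{On the elliptic nonabelian Fourier transform for unipotent representations of $p$-adic groups}, arXiv:1604.00604.

\bibitem[Cl]{Cl} L. Clozel, \emph{Characters of non-connected, reductive $p$-adic groups}, Canad. J. Math. 39 (1987).

\bibitem[CF]{CF} R. Curto, L. Fialkow, \emph{Solution of the truncated complex moment problem for flat data}, Mem. Amer. Math. Soc. 119 (1996).

\bibitem[Da]{Da} J.-F. Dat, \emph{On the $K_0$ of a $p$-adic group}, Invent. Math. 140 (2000).

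\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024); arXiv:2203.04929.

\bibitem[De]{De} T. Deshpande, \emph{Shintani descent for algebraic groups and almost characters of unipotent groups}, Compos. Math. 152 (2016).

\bibitem[DM]{DM} F. Digne, J. Michel, \emph{Fonctions $L$ des vari\'et\'es de Deligne--Lusztig et descente de Shintani}, M\'em. Soc. Math. France 20 (1985).

\bibitem[GLMS]{GLMS} I. Glazer, E. Lapid, Z. Mao, M. Shusterman, \emph{Linear support bounds for supercuspidal matrix coefficients of $p$-adic groups}, arXiv:2611.27688.

\bibitem[GHKR]{GHKR} U. G\"ortz, T. Haines, R. Kottwitz, D. Reuman, \emph{Affine Deligne--Lusztig varieties in affine flag varieties}, Compos. Math. 146 (2010).

\bibitem[HHZ]{HHZ} X. He, A. Heleodoro, X. Zhu, \emph{Tame character sheaves and Newton stratification on loop groups}, arXiv:2612.31927.

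\bibitem[He]{He} V. Heiermann, \emph{D\'ecomposition spectrale et repr\'esentations sp\'eciales d'un groupe r\'eductif $p$-adique}, J. Inst. Math. Jussieu 3 (2004).

\bibitem[Kaw]{Kaw} N. Kawanaka, \emph{Shintani lifting and Gelfand--Graev representations}, Proc. Sympos. Pure Math. 47, Part 1 (1987).

\bibitem[Ka]{Ka} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).

\bibitem[KY]{KY} D. Kazhdan, A. Yom Din, \emph{On tempered representations}, J. Reine Angew. Math. 788 (2022); arXiv:2111.11970.

\bibitem[Ko]{Ko} R. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).

\bibitem[KR]{KR} R. Kottwitz, J. Rogawski, \emph{The distributions in the invariant trace formula are supported on characters}, Canad. J. Math. 52 (2000).

\bibitem[La]{La} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).

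\bibitem[Lu]{Lu} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, Princeton, 1984.

\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Unipotent almost characters of simple $p$-adic groups}, Ast\'erisque 370 (2015).

\bibitem[Me]{Me} R. Meyer, \emph{Homological algebra for Schwartz algebras of reductive $p$-adic groups}, in: Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem[MS]{MS} R. Meyer, M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).

\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Paquets stables de repr\'esentations temp\'er\'ees et de r\'eduction unipotente pour $SO(2n+1)$}, Invent. Math. 152 (2003).

\bibitem[MW2]{MW2} C. M\oe glin, J.-L. Waldspurger, \emph{La formule des traces locale tordue}, Mem. Amer. Math. Soc. 251 (2018); first part at arXiv:1205.1100.

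\bibitem[OS]{OS} E. Opdam, M. Solleveld, \emph{Extensions of tempered representations}, Geom. Funct. Anal. 23 (2013).

\bibitem[RZ]{RZ} M. Rapoport, T. Zink, \emph{A finiteness theorem in the Bruhat--Tits building: an application of Landvogt's embedding theorem}, Indag. Math. 10 (1999).

\bibitem[SS]{SS} P. Schneider, U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem[Sh]{Sh} T. Shoji, \emph{Shintani descent for algebraic groups over a finite field, I}, J. Algebra 145 (1992).

\bibitem[Si1]{Si1} A. Silberger, \emph{Introduction to harmonic analysis on reductive $p$-adic groups}, Math. Notes 23, Princeton, 1979.

\bibitem[Si2]{Si2} A. Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).

\bibitem[So]{So} M. Solleveld, \emph{On the classification of irreducible representations of affine Hecke algebras with unequal parameters}, Represent. Theory 16 (2012).

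\bibitem[So2]{So2} M. Solleveld, \emph{Parameters of Hecke algebras for Bernstein components of $p$-adic groups}, arXiv:2103.13113.

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[Zh]{Zh} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

\end{thebibliography}
\end{document}
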